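# On the Tamagawa numbers of local fields

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. The fundamental line
2. Representations with finite image
3. The dual exponential map at highly ramified characters
4. Transport along the weight disc
5. The vanishing of $\delta(V)$

References

## Introduction

This paper proves the local Tamagawa number conjecture $C_{EP}$ of Fontaine and Perrin-Riou, [12], [22], for every de Rham representation of the Galois group of a $p$-adic field. The conjecture measures integral Galois cohomology against de Rham cohomology. It is the local condition at $p$ for the Bloch–Kato conjecture on special values of $L$-functions to be compatible with the functional equation.

Its first case is a statement about $K$-theory. Let $K$ be a finite extension of $\mathbb Q_p$ and let $n\geq2$. For $p$ odd, the theorem of Hesselholt and Madsen, [15, Th. A], gives
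$$K_{2n-1}(K,\mathbb Z_p)=H^1(K,\mathbb Z_p(n)),\qquad K_{2n-2}(K,\mathbb Z_p)=H^2(K,\mathbb Z_p(n)).$$
This determines the groups up to isomorphism. To relate them to zeta values, one also needs the volume of the first group with respect to the Bloch–Kato exponential map. The conjecture predicts this volume, and it does so with $\mathbb Z_p(n)$ replaced by any lattice in a de Rham representation, such as the étale cohomology of a variety with arbitrary reduction.

Inducing the representation, we may take the base field to be $\mathbb Q_p$. So let $V$ be a de Rham representation of $G_{\mathbb Q_p}$ over a finite extension $E$ of $\mathbb Q_p$, and let $T\subset V$ be a stable lattice. Up to an unramified period, the *fundamental line* is
$$\Delta(V)=\det R\Gamma(\mathbb Q_p,V)\otimes\det V.$$
It contains the lattice $\Delta(T)$. It also has a canonical basis $\xi(V)$, built from the exponential and dual exponential maps, the factorials of the Hodge–Tate weights, and the local constant of Deligne and Langlands. We recall the definition in Section 1. Let $\delta(V)\in\mathbb Q$ be the valuation of $\xi(V)$ with respect to $\Delta(T)$. The main result is:

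**Theorem A.** *For every prime $p$ and every de Rham representation $V$, the element $\xi(V)$ generates $\Delta(T)$. That is, $\delta(V)=0$.*

Several cases were known. Bloch and Kato treated $\mathbb Q_p(n)$ over unramified fields, [5], and Benois and Berger treated crystalline representations over such fields, [1]. Representations of rank one are due to Kato, [17], and those of rank two to Nakamura and Rodrigues Jacinto, [21], [25]. If $\rho$ has finite image, the cases of $\rho$ and $\rho(1)$ are contained in the work of Breuning, [6]. The case of $\mathbb Q_p(n)$ over an arbitrary $p$-adic field was settled by Flach, Krause, and Morin, [11], by means of prismatic cohomology, after work of Daigle and Flach on tamely ramified fields, [9].

We spell out one consequence for $K$-theory. Let $\alpha\colon G_K\to\mathcal O_E^\times$ be a character of finite order prime to $p$, and let $L/K$ be the cyclic extension that it defines. Write $M^\alpha=(M\otimes_{\mathbb Z_p}\mathcal O_E(\alpha))^{\operatorname{Gal}(L/K)}$. Let $a$ be the exponent of the Artin conductor of $\operatorname{Ind}_K^{\mathbb Q_p}\alpha$. Let $f_\alpha$ be the residue degree of $K$ if $\alpha$ is unramified, and zero otherwise. We write lengths $\ell$ and indices additively, normalized by $v(p)=1$.

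**Theorem B.** *For $p$ odd and $n\geq 2$,*
$$[K_{2n-1}(L,\mathbb Z_p)^\alpha:\exp(\mathcal O_L^\alpha)]-\ell(K_{2n-2}(L,\mathbb Z_p)^\alpha)=-[K:\mathbb Q_p]\,v((n-1)!)-(n-1)a-nf_\alpha .$$

For $\alpha=1$ this is the theorem of [11], which we do not use.

The proof of Theorem A has two parts. Let $\Gamma$ be the Galois group of $\mathbb Q_p(\mu_{p^\infty})$ over $\mathbb Q_p$, and let $\mathcal W$ be the open disc of characters of $\Gamma$ that are trivial on the torsion subgroup. The first part is an estimate near the boundary of this disc.

**Theorem C.** *Suppose that $\operatorname{Fil}^0D_{\rm dR}(V)=D_{\rm dR}(V)$. Then*
$$\liminf\delta(V\otimes\eta)\geq0,$$
*as the conductor of the finite order character $\eta\in\mathcal W$ tends to infinity.*

The second part carries the estimate into the interior.

**Theorem D.** *For every de Rham character $\kappa\in\mathcal W$, one has $\delta(V\otimes\kappa)=\delta(V)$.*

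Together they give $\delta(V)\geq0$ for all $V$, and duality turns this into an equality.

The use of cyclotomic deformations in this problem goes back to Perrin-Riou. Our starting point is that a unit on a disc has constant absolute value. Hence the difference $\delta(V\otimes\kappa)-\delta(V)$ can be defined without a lattice, and it makes sense for every de Rham $(\varphi,\Gamma)$-module. In this larger category it is additive, and it does not depend on the Hodge filtration. The latter fact is a form of the theorem of Ishida and Nakamura, [16]. One is thus reduced to the module of a representation $\rho$ with finite image, with its Frobenius multiplied by a scalar $\lambda$. We show that the difference is an *affine* function of $v(\lambda)$. For $\kappa$ of finite order it vanishes at $\lambda=1$ and at $\lambda=p^{-1}$, since these values correspond to the classical cases $\rho$ and $\rho(1)$. For the remaining characters, the two zeros are supplied by the inequality of Theorem C.

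Kato and Fukaya–Kato, [17], [14], conjecture further that the elements $\xi(V)$ satisfy congruences as $V$ varies. We do not prove these congruences.

Throughout, $p$ is any prime and $v$ is the valuation on $\overline{\mathbb Q}_p$ with $v(p)=1$. The coefficient field $E\subset\overline{\mathbb Q}_p$, with valuation ring $\mathcal O$, is enlarged whenever convenient. We normalize lengths by $\ell(\mathcal O/c)=v(c)$. For a finitely generated $\mathcal O$-module $M$ and a lattice $\Lambda\subset M\otimes E$, we put $[M:\Lambda]=v(\det\Lambda/\det M)$; this counts the torsion of $M$. We fix a compatible system of primitive $p^n$-th roots of unity $\zeta_n$ and let $K_n=\mathbb Q_p(\zeta_n)$. The cyclotomic character is $\chi=\omega\langle\chi\rangle$, where $\omega$ is the Teichmüller character (of conductor $4$ if $p=2$) and $\langle\chi\rangle\in\mathcal W$. Since only valuations matter, we ignore signs in determinants.

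## 1. The fundamental line

**1.1.** We use $(\varphi,\Gamma)$-modules over the Robba ring with coefficients in $E$; see [2], [18], and [19]. The variable is $\pi$, and $t=\log(1+\pi)$. The module attached to $V$ is $D(V)$, and its cohomology is the Galois cohomology of $V$.

Let $D$ be de Rham of rank $d$. We write $k_1,\dots,k_d$ for the jumps of the filtration of $D_{\rm dR}(D)$, and $h$ for their sum. The jump of $E(-k)$ is $k$. For $n$ large there is a $\Gamma$-equivariant localization map $\iota_n$, defined on the elements of $D$ that converge at $\zeta_n-1$, with values in $K_n((t))\otimes D_{\rm dR}(D)$. It satisfies
$$\iota_n(\pi)=\zeta_ne^{t/p^n}-1,\qquad \iota_{n+1}\varphi=\iota_n,$$
and it takes a basis of $D$ to a basis of the lattice
$$\sum_i t^{-i}K_n[[t]]\otimes\operatorname{Fil}^iD_{\rm dR}(D).\tag{1.1.1}$$

By the $p$-adic monodromy theorem, $D$ has a Weil–Deligne representation $W(D)$. Let $u(\lambda)$ be the unramified character that takes a geometric Frobenius to $\lambda$. Then $W(D(\rho(-j)))=\rho\otimes u(p^j)$, if $\rho$ has finite image.

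Berger has shown that de Rham $(\varphi,\Gamma)$-modules are equivalent to filtered $(\varphi,N,G_{\mathbb Q_p})$-modules, with no admissibility condition, [4]. So for $E$ large enough, a subrepresentation of $W(D)$ determines a saturated submodule of $D$. Moreover, $D$ is determined by $W(D)$ and the filtration, which may be prescribed at will. Changing the filtration changes $D$ inside $D[1/t]$ according to (1.1.1).

**1.2.** We recall the definition of $\xi$ in the form given by Nakamura, [20, §3], following [12] and [14]. There is an exact sequence
$$\begin{aligned}0\to H^0(D)&\to D_{\rm cris}(D)\to D_{\rm cris}(D)\oplus D_{\rm dR}(D)/\operatorname{Fil}^0\to H^1(D)\\ &\to D_{\rm cris}(D^*(1))^*\oplus\operatorname{Fil}^0D_{\rm dR}(D)\to D_{\rm cris}(D^*(1))^*\to H^2(D)\to0.\end{aligned}\tag{1.2.1}$$
The maps between the crystalline terms are $1-\varphi$ and its transpose. The maps between the de Rham terms and $H^1(D)$ are $\exp$ and $\exp^*$. The map $\exp$ is the connecting map for $D\subset D[1/t]$. The map $\exp^*$ is induced by $\iota_n$, once the first $\Gamma$-cohomology group of (1.1.1) is identified with $\operatorname{Fil}^0$ by cup product with $\log\chi$.

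Cancelling the repeated terms in (1.2.1), we obtain a basis
$$\theta(D)\in\det R\Gamma(D)\otimes\det D_{\rm dR}(D).$$
For example, suppose that the crystalline terms vanish and that all jumps are nonnegative. Then $\theta(D)=z^{-1}\otimes\exp^*(z)$ for any basis $z$ of $\det H^1(D)$.

Let $\varepsilon(D)$ be the local constant of the Weil–Deligne representation $W(D)$, [10]. We use the additive character $p^{-n}\mapsto\zeta_n$, the measure for which $\mathbb Z_p$ has volume one, and the reciprocity map that takes uniformizers to geometric Frobenius elements. For a character $\eta$ of $\Gamma$ of conductor $p^n>1$,
$$\varepsilon(\eta)=\tau(\eta^{-1}),\qquad \tau(\eta)=\sum_{\sigma\in\operatorname{Gal}(K_n/\mathbb Q_p)}\eta(\sigma)\sigma(\zeta_n),\qquad\tau(\eta)\tau(\eta^{-1})=\pm p^n .$$
The constant $\varepsilon(D)$ lies in $K_n\otimes E$ for $n$ large. We compute valuations of elements of this ring through the multiplication map to $\overline{\mathbb Q}_p$.

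The module $\det D$ has a basis $x$, unique up to $E^\times$, on which $\varphi$ and $\Gamma$ act by scalars. Let $\mathcal L(D)=Ex$. The formula
$$f(x)=\varepsilon(D)^{-1}\,t^h\,\iota_n(\varphi^nx)$$
defines an isomorphism $f\colon\mathcal L(D)\to\det D_{\rm dR}(D)$. Finally, let $\Gamma^*(r)=(r-1)!$ for $r\geq1$, let $\Gamma^*(r)=(-1)^r/(-r)!$ for $r\leq0$, and put $\Gamma^*(D)=\prod_l\Gamma^*(-k_l)^{-1}$.

*Definition* 1.2.2. The fundamental line and its canonical basis are
$$\Delta(D)=\det R\Gamma(D)\otimes\mathcal L(D),\qquad \xi(D)=\Gamma^*(D)\cdot(1\otimes f^{-1})(\theta(D)).$$

Suppose that $D=D(V)$. Then $\mathcal L(D)$ has a lattice $\mathcal L(T)$, whose generator is a generator of $\det T$ times a unit of $W(\overline{\mathbb F}_p)\otimes\mathcal O$. We put $\Delta(T)=\det R\Gamma(\mathbb Q_p,T)\otimes\mathcal L(T)$. By Tate's Euler characteristic formula, this lattice does not depend on $T$. This defines $\delta(V)$. The construction commutes with extension of scalars along any $\mathbb Q_p$-embedding of coefficient fields, so $\delta(V)$ is unchanged by such extensions.

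**1.3.** We use the following known results.

(i) The cohomology of a $(\varphi,\Gamma)$-module over an affinoid algebra is a perfect complex whose formation commutes with base change, [18, §4.4]. For families of Galois representations it agrees with Galois cohomology, [23]. Hence the fundamental lines of a family form a line bundle.

(ii) For an exact sequence $0\to D'\to D\to D''\to0$ of de Rham modules, $\xi(D)=\xi(D')\otimes\xi(D'')$, [20, §3].

(iii) The bases $\xi(V)$ and $\xi(V^*(1))$ correspond under Tate duality, [14, §3.3], [20, §3]. Since this duality holds integrally,
$$\delta(V^*(1))=-\delta(V).\tag{1.3.1}$$

(iv) For a family of rank one over an affinoid algebra, the line bundle $\Delta$ has a generator whose value at every de Rham point is $\xi$. This is Nakamura's extension, [20, §§3–4], of Kato's theorem.

## 2. Representations with finite image

**2.1.** The result of this section is known; see [6]. Its main point is Fröhlich's comparison of resolvents with Gauss sums, [13]. We give the proof in the present normalization.

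**Proposition 2.1.1.** *If $\rho$ has finite image, then $\delta(\rho)=\delta(\rho(1))=0$.*

*Proof.* By (1.3.1) it suffices to treat $\rho(1)$. The function $\rho\mapsto\delta(\rho(1))$ is additive and invariant under conjugation of the coefficients over $\mathbb Q_p$. By Artin's induction theorem, we may assume that $\rho$ is induced from a character $\alpha\beta$, where $\alpha$ has order prime to $p$ and $\beta$ has $p$-power order.

If $\beta\neq1$, the characters $\alpha\beta^i$ with $i$ prime to $p$ are conjugate over $\mathbb Q_p$. Their sum is the difference of the representations induced from the restrictions of $\alpha$ to $\ker\beta$ and to $\ker\beta^p$. So we may assume that $\rho=\operatorname{Ind}_K^{\mathbb Q_p}\alpha$. We use the notation of Theorem B, and put $V=\rho(1)$ and $T=\operatorname{Ind}\mathcal O(\alpha)(1)$.

We split (1.2.1) at $H^1_f(V)$. By Kummer theory, $H^1_f(T)=(1+\mathfrak m_L)^\alpha$. The second half of the sequence vanishes if $\alpha$ is ramified. If $\alpha$ is unramified, it is dual to the sequence given by $1-\varphi$ on the lattice $(W(\overline{\mathbb F}_p)\otimes\mathcal O(\alpha^{-1}))^{G_K}$. The kernel and cokernel of this map are the unramified cohomology groups of $\mathcal O(\alpha^{-1})$. They are zero for $\alpha\ne1$, and for $\alpha=1$ they are the $\mathcal O$-duals of $H^2(T)$ and $H^1(T)/H^1_f(T)$. So the second half contributes a unit.

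The first half is
$$0\to D_{\rm cris}(V)\to D_{\rm cris}(V)\oplus L^\alpha\to H^1_f(V)\to0.$$
It identifies $b\in\det L^\alpha$ with $\det(1-\varphi)^{-1}\exp(b)$, where $\exp$ is the usual exponential map, and $v(\det(1-\varphi))=-f_\alpha$. The groups $\mathfrak m_L$ and $1+\mathfrak m_L$ have filtrations with the same graded pieces, and $\exp$ is an isomorphism on the deep steps. Hence $\exp$ takes $\det\mathfrak m_L^\alpha$ to $\det H^1_f(T)$. Since $\ell(\mathcal O_L^\alpha/\mathfrak m_L^\alpha)=f_\alpha$, a generator $b$ of $\det\mathcal O_L^\alpha$ corresponds to a generator of $\det H^1_f(T)$.

Let $R$ be the ratio, under the comparison isomorphism, of $b$ to a generator of $\det\operatorname{Ind}\mathcal O(\alpha)$. We have shown that
$$\delta(V)=v(R)+v(\varepsilon(\rho(1)))=v(R)-v(\varepsilon(\rho^*)).$$
It remains to prove that
$$v(R)=v(\varepsilon(\rho^*)).\tag{2.1.2}$$

Let $K$ have discriminant $d_K$, ramification index $e$, and residue field $k$ with $q=p^f$ elements. Since $L/K$ is tame, $\mathcal O_L^\alpha$ is free over $\mathcal O_K\otimes\mathcal O$ on one generator $y$. So
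$$v(R)=\tfrac12v(d_K)+\sum_\sigma v(\sigma y),$$
where $\sigma$ runs over the embeddings of $K$ in $\overline{\mathbb Q}_p$, each extended to $L$.

Let $\omega_\sigma$ be the Teichmüller character of $k^\times$ given by $\sigma$. Write the restriction of $\alpha$ to the units as $\omega_\sigma^{-s(\sigma)}$, with $0\leq s(\sigma)<q-1$. A unit acts on a $(q-1)$-st root of a uniformizer through its Teichmüller representative. Therefore $v(\sigma y)=s(\sigma)/(e(q-1))$. If $s$ is one of the numbers $s(\sigma)$, the sum over $\sigma$ is the sum of the fractional parts of $p^is/(q-1)$ for $0\leq i<f$. By Stickelberger's theorem, this is the valuation of the Gauss sum
$$g=\sum_{c\in k^\times}\alpha(c)\,\zeta_1^{\operatorname{tr}(c)}.$$

On the other hand, local constants are inductive in degree zero, so $v(\varepsilon(\rho^*))=v(\varepsilon(\operatorname{Ind}1))+v(g)$. The representation $\operatorname{Ind}1$ is self-dual with conductor $d_K$, so $v(\varepsilon(\operatorname{Ind}1))=\frac12v(d_K)$. This proves (2.1.2). ∎

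## 3. The dual exponential map at highly ramified characters

**3.1.** In this section we prove Theorem C. Let $\mathbf D$ be the étale $(\varphi,\Gamma)$-module of $T$ over the $p$-adic completion of $\mathcal O((\pi))$, and let $\psi$ be the usual left inverse of $\varphi$. We use three theorems of Fontaine and Cherbonnier–Colmez, [7], [8]; see also [3].

First, $\mathbf D$ has an overconvergent basis $e_1,\dots,e_d$, which is also a basis of $D(V)$. Second, the Iwasawa cohomology $H^1_{\rm Iw}(T)=\varprojlim H^1(K_n,T)$ is isomorphic to $\mathbf D^{\psi=1}$, and the elements of $\mathbf D^{\psi=1}$ converge on a fixed annulus. Third, if $y\in\mathbf D^{\psi=1}$ has image $y_n\in H^1(K_n,T)$, then for $n$ large,
$$\exp^*(y_n)=p^{-n}\,\partial\iota_n(y).\tag{3.1.1}$$
Here $\partial$ denotes the coefficient of $t^0$.

For $g=\sum a_l\pi^l$ with $a_l\in\mathcal O$ and for $r>0$, put
$$w_r(g)=\inf_l\,(l+v(a_l)/r).$$
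We have $w_r(gg')\geq w_r(g)+w_r(g')$, and $w_r(g)$ does not decrease when $r$ decreases. The series $g$ is overconvergent if and only if $w_r(g)>-\infty$ for some $r$. For $y=\sum g_je_j$, let $w_r(y)=\min_j w_r(g_j)$. The next lemma is a form of the estimates in [8].

**Lemma 3.1.2.** *There exist $r>0$ and $c>0$ such that*
$$\mathbf M=\{y\in\mathbf D\mid w_r(y)\geq-c\}$$
*contains $\mathbf D^{\psi=1}$ and is stable under $\psi$ and under multiplication by $\mathcal O[[\pi]]$.*

*Proof.* Let $r\leq1$. Then $\varphi(\pi)=\pi^p(1+z)$ with $w_{r/p}(z)>0$. So $\pi^i\varphi(a\pi^l)$ is equal to $a\pi^{i+pl}$ up to terms of larger $w_{r/p}$. By successive approximation, we can write
$$g=\sum_{0\leq i<p}\pi^i\varphi(g_i),\qquad i+pw_r(g_i)\geq w_{r/p}(g)\geq w_r(g).$$
Since $\psi(\pi^i)=(-1)^i$ for $0\le i<p$, it follows that $w_r(\psi g)\geq w_r(g)/p-1$.

Let $P$ be the matrix of $\varphi$. In coordinates, $\psi$ acts on $\mathbf D$ by $g\mapsto\psi(P^{-1}g)$. Choose $r$ so small that $w_r(P^{-1})\geq-c_0$ for some $c_0>0$, and that $w_r>-\infty$ on $\mathbf D^{\psi=1}$. Then
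$$w_r(\psi y)\geq(w_r(y)-c_0)/p-1,$$
and $c=c_0+p$ has the required properties. ∎

**3.2.** Assume now that the jumps $k_l$ of $V$ are nonnegative. Let $a_1,\dots,a_d$ be a basis of $D_{\rm dR}(V)$ adapted to the filtration, where $a_l$ has jump $k_l$. Let $\eta\in\mathcal W$ have finite order and conductor $p^n$. We write $T_\eta$ and $V_\eta$ for the twists by $\eta$, with coefficients in the valuation ring $\mathcal O_\eta$ of $E(\eta)$ and in $E(\eta)$, respectively. We view
$$D_{\rm dR}(V_\eta)=(K_n\otimes D_{\rm dR}(V)\otimes\eta)^\Gamma$$
inside $\overline{\mathbb Q}_p\otimes_ED_{\rm dR}(V)$.

An element $y\in\mathbf D^{\psi=1}$ gives a class $y_\eta\in H^1(\mathbb Q_p,T_\eta)$, by twisting $y_n$ and taking the corestriction. By (3.1.1),
$$\exp^*(y_\eta)=p^{-n}\operatorname{pr}_\eta(\partial\iota_n(y)),\qquad\operatorname{pr}_\eta=\sum_{\sigma\in\operatorname{Gal}(K_n/\mathbb Q_p)}\eta(\sigma)\sigma.$$
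Sums of this kind are also evaluated by means of Gauss sums in [26].

**Proposition 3.2.1.** *Let $x$ generate $\mathcal L(T)$, and define $\Omega$ by $t^h\iota_n(\varphi^nx)=\Omega\cdot a_1\wedge\dots\wedge a_d$. Let $\epsilon>0$. If $n$ is large enough, then for all $z_1,\dots,z_d$ in the $\mathcal O_\eta$-span of the classes $y_\eta$,*
$$v\Big(\frac{\exp^*(z_1)\wedge\dots\wedge\exp^*(z_d)}{a_1\wedge\dots\wedge a_d}\Big)\geq d\,(v(\tau(\eta))-n)-nh-\sum_lv(k_l!)+v(\Omega)-\epsilon.$$

*Proof.* Note that $\Omega$ does not depend on $n$, for $n$ large. Fix a large integer $\nu$ such that $r_\nu=v(\zeta_\nu-1)<r$. Let $n\geq2\nu$ and $m=n-\nu$. For $i$ prime to $p$, let $\gamma_i\in\Gamma$ be the element with $\chi(\gamma_i)=i$.

We decompose $y$ in the basis $(1+\pi)^i$ over the image of $\varphi^m$. The terms with $p\mid i$ add up to $\varphi\psi(y)=\varphi(y)$, so
$$y=\varphi(y)+\sum_{0<i<p^m,\ p\nmid i}\gamma_i\big((1+\pi)\varphi^m(u_i)\big),\qquad u_i=\psi^m\big((1+\pi)^{-1}\gamma_i^{-1}y\big).$$
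Since $\gamma_i^{-1}y\in\mathbf D^{\psi=1}$, Lemma 3.1.2 shows that $u_i\in\mathbf M$. The element $\iota_n\varphi(y)=\iota_{n-1}(y)$ has coefficients in $K_{n-1}$, so its constant term is annihilated by $\operatorname{pr}_\eta$. Therefore
$$\exp^*(y_\eta)=p^{-n}\sum_i\eta(\gamma_i)^{-1}\operatorname{pr}_\eta\big(\zeta_n\,\partial(e^{t/p^n}\iota_\nu(u_i))\big).\tag{3.2.2}$$

Since $2m\geq n$, the map $s\mapsto\eta(\gamma_{1+sp^m})^{-1}$ is a faithful character of $\mathbb Z/p^\nu$. We write it as $s\mapsto\zeta_\nu^{bs}$ with $b$ prime to $p$. Then
$$\operatorname{pr}_\eta(\zeta_n\zeta_\nu^s)=\operatorname{pr}_\eta(\zeta_n^{1+sp^m})=\tau(\eta)\zeta_\nu^{bs}.$$
So on $K_\nu\otimes E$ we have
$$\operatorname{pr}_\eta(\zeta_n\cdot-)=\tau(\eta)\cdot j,\tag{3.2.3}$$
where $j\colon K_\nu\otimes E\to\overline{\mathbb Q}_p$ is the $E$-algebra map with $j(\zeta_\nu)=\zeta_\nu^b$. It depends on $\eta$, but not on $i$ or $y$.

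By (1.1.1), there is an invertible matrix $M(t)$ over $(K_\nu\otimes E)[[t]]$ such that
$$\iota_\nu(e_s)=\sum_lM_{sl}(t)\,t^{-k_l}a_l.$$
Let $u=\sum g_se_s\in\mathbf M$. The constant term of $j\iota_\nu(g_s)$ has valuation at least $-cr_\nu$. Each higher coefficient is bounded independently of $u$, since the $g_s$ are uniformly bounded on an annulus around $\zeta_\nu-1$. For any power series $G(t)=\sum G_st^s$, the coefficient of $t^k$ in $e^{t/p^n}G(t)$ is
$$\frac{p^{-nk}}{k!}\big(G_0+kp^nG_1+k(k-1)p^{2n}G_2+\cdots\big).$$
For fixed $\nu$, the terms after $G_0$ tend to zero uniformly in $u$ as $n\to\infty$. We combine this with (3.2.2) and (3.2.3). For $n$ large in terms of $\nu$, we find
$$\exp^*(y_\eta)=p^{-n}\tau(\eta)\sum_l\frac{p^{-nk_l}}{k_l!}\,\big(\mathbf c\cdot jM(0)\big)_l\;a_l,$$
where $\mathbf c$ is a row vector whose entries have valuation at least $-cr_\nu$. The same then holds for every $\mathcal O_\eta$-linear combination of the classes $y_\eta$. Taking determinants, we get the stated inequality with $v(j\det M(0))-dcr_\nu$ in place of $v(\Omega)-\epsilon$.

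Finally, $e_1\wedge\dots\wedge e_d=gx$ for an overconvergent series $g$ with coefficients in $\mathcal O$, and $\varphi$ multiplies $x$ by a unit. So $\det M(0)$ is $g(\zeta_\nu-1)\Omega$ times a unit. The group $\Gamma$ acts on $\Omega$ by a character of finite order, so $v(j\Omega)=v(\Omega)$. Hence $v(j\det M(0))\geq v(\Omega)-c'r_\nu$, with $c'$ independent of $\nu$. It remains to take $\nu$ so large that $(dc+c')r_\nu<\epsilon$. ∎

**3.3.** *Proof of Theorem C.* For $n$ large, $W(V_\eta)$ has no inertia invariants. So the crystalline terms in (1.2.1) vanish, and $\exp^*$ is an isomorphism from $H^1(V_\eta)$ to $D_{\rm dR}(V_\eta)$.

We first check that the finite groups involved are negligible. By Tate duality, $H^2_{\rm Iw}(T)$ is a finitely generated $\mathcal O$-module. So it is annihilated by $Q(\gamma)$, where $Q$ is a monic polynomial over $\mathcal O$ and $\gamma$ generates $\chi^{-1}(1+2p\mathbb Z_p)$. By descent, $H^2(T_\eta)$ and the quotient of $H^1(T_\eta)$ by the span of the $y_\eta$ are
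$$\operatorname{Tor}_i^{\mathcal O[[\Gamma]]}(H^2_{\rm Iw}(T),\mathcal O_\eta),\qquad i=0,1.$$
Both are annihilated by the value of $Q$ at a root of unity whose order tends to infinity with $n$. The valuation of this value tends to zero. The group $H^2(T_\eta)$ has at most $d$ generators, so its length tends to zero. The same holds for the torsion of $H^1(T_\eta)$, which is dual to $H^2(T_\eta^*(1))$.

It follows from Definition 1.2.2 that
$$\delta(V_\eta)=\sum_lv(k_l!)+v\Big(\frac{\exp^*(z)}{a_1\wedge\dots\wedge a_d}\Big)+v(\varepsilon(V_\eta))-v(\Omega)+o(1),$$
where $z$ is the exterior product of a basis of $H^1(T_\eta)$ modulo torsion. After multiplication by a scalar of valuation $o(1)$, this basis lies in the span of the $y_\eta$. So Proposition 3.2.1 gives
$$\delta(V_\eta)\geq v(\varepsilon(V_\eta))-d\,(n-v(\tau(\eta)))-nh-o(1).$$

By Deligne's formula for highly ramified twists, [10, Lemme 4.16], for $n$ large there is an element $c_\eta\in\mathbb Q_p^\times$ of valuation $n$ such that
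$$\varepsilon(V_\eta)=\det W(V)(c_\eta)\cdot\varepsilon(\eta)^d.$$
The character $\det V$ is the product of $\chi^{-h}$, an unramified character, and a character of finite order. So the first factor has valuation $nh$. The second has valuation $d(n-v(\tau(\eta)))$. The theorem follows. ∎

## 4. Transport along the weight disc

**4.1.** The de Rham characters in $\mathcal W$ are the characters $\kappa=\eta\langle\chi\rangle^w$ with $\eta$ of finite order and $w\in\mathbb Z$. The weight $w$ extends to an analytic function on $\mathcal W$. We write $D\kappa$ for the twist of $D$ by $\kappa$.

Let $D$ and $\kappa$ be de Rham. Choose a closed disc $\operatorname{Sp}B\subset\mathcal W$ that contains $1$ and $\kappa$, and let $D_B$ be the twist of $D$ by the universal character. Since $B$ is a principal ideal domain, $\Delta(D_B)$ has a generator $s$.

*Definition* 4.1.1. We put
$$b(D,\kappa)=v\big(\xi(D\kappa)/s(\kappa)\big)-v\big(\xi(D)/s(1)\big).$$

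A unit of $B$ has the same valuation at all points, so this is independent of the choices.

**Lemma 4.1.2.** *The number $b(D,\kappa)$ is additive in exact sequences and vanishes if $D$ has rank one. Moreover,*
$$b(D(V),\kappa)=\delta(V\otimes\kappa)-\delta(V).$$

*Proof.* The first two statements follow from (ii) and (iv) of Section 1.3. For the third, let $\Lambda$ be the completed group ring over $\mathcal O$ of $\Gamma$ modulo torsion. The Galois cohomology of $T\otimes\Lambda$ is a perfect complex over this local ring, and it commutes with specialization. So its fundamental line has a generator, whose value at each $\kappa$ generates $\Delta(T\otimes\kappa)$. By (i), we may take this generator for $s$. ∎

We call $D$ *cuspidal* if $W(D)$ is absolutely irreducible of dimension greater than one. Then no twist of $W(D)$ by a character has inertia invariants. So for every de Rham $\kappa$, the groups $H^0(D\kappa)$ and $H^2(D\kappa)$ vanish, and (1.2.1) becomes
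$$0\to D_{\rm dR}(D\kappa)/\operatorname{Fil}^0\xrightarrow{\exp}H^1(D\kappa)\xrightarrow{\exp^*}\operatorname{Fil}^0D_{\rm dR}(D\kappa)\to0.\tag{4.1.3}$$

**4.2.** The next proposition also follows from the main theorem of [16], which compares $\xi$ for $D$ and for its $p$-adic differential equation. We prove the case that we need.

**Proposition 4.2.1.** *If $D$ is cuspidal, then $b(D,\kappa)$ depends only on $W(D)$ and $\kappa$.*

*Proof.* Choose a basis of $D_{\rm dR}(D)$ adapted to the filtration. We can pass to the trivial filtration by changing one jump at a time, by one unit. So it suffices to compare $D$ with the submodule $D'$ obtained by lowering the jump of a basis vector $a$ from $j$ to $j-1$. We have $\mathcal L(D')=t\mathcal L(D)$, and the isomorphisms $f$ for $D'$ and $D$ agree under this identification.

By (1.1.1), the quotient $Q=D_B/D'_B$ is
$$Q=\varinjlim_n\ \prod_{m\geq n}K_m\otimes B\cdot t^{-j}a,$$
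where $\varphi$ shifts the factors. So $\varphi-1$ is surjective, and its kernel is the union of the modules $K_m\otimes B\cdot t^{-j}a$.

Let $\sigma_m$ generate the subgroup of $\Gamma$ that fixes $K_m$, and let $c_m=\log\chi(\sigma_m)$. For $m$ large, $\sigma_m$ acts on $B\cdot t^{-j}a$ by $\exp(c_m(w-j))$, which is close to $1$. Therefore $\sigma_m-1$ is invertible on $(K_{m+1}/K_m)\otimes B\cdot t^{-j}a$. By the normal basis theorem and Shapiro's lemma, $R\Gamma(Q)$ is the complex in degrees $0$ and $1$ given by multiplication by $\exp(c_m(w-j))-1$ on $B$. This element is $c_m(w-j)$ times a unit that takes the value $1$ where $w=j$. Rescaling in degree one, we get
$$R\Gamma(Q)\simeq[\,B\xrightarrow{\,w-j\,}B\,].$$
At a point with $w=j$, the two basis elements are a generator of $H^0$ and its cup product with $\log\chi$. The two basis elements give a generator $q$ of $\det R\Gamma(Q)$, and hence an isomorphism
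$$\Delta(D'_B)\xrightarrow{\ \sim\ }\Delta(D_B),\qquad s'\mapsto s'\otimes q .$$
It is enough to show that this isomorphism takes $\xi(D'\kappa)$ to $\pm\xi(D\kappa)$ for every de Rham $\kappa\in\operatorname{Sp}B$.

Suppose that $w=w(\kappa)$ is different from $j$. Then the inclusion identifies the sequences (4.1.3) for $D'\kappa$ and $D\kappa$. So the elements $\theta$ correspond, and $q$ specializes to the scalar $w-j$. This agrees with
$$\Gamma^*(D\kappa)/\Gamma^*(D'\kappa)=\Gamma^*(w-j+1)/\Gamma^*(w-j)=w-j.$$

Suppose that $w=j$. The factors $\Gamma^*$ are now equal, and we have an exact sequence
$$0\to H^0(Q_\kappa)\to H^1(D'\kappa)\to H^1(D\kappa)\to H^1(Q_\kappa)\to0 .$$
Let $a'\in D_{\rm dR}(D\kappa)$ be the twist of $a$. It lies in $\operatorname{Fil}^0$ for $D\kappa$, but not for $D'\kappa$. It spans $H^0(Q_\kappa)$, and $a'\cup\log\chi$ spans $H^1(Q_\kappa)$. By the description of $\exp$ and $\exp^*$ in Section 1.2, the first map takes $a'$ to $\pm\exp(a')$. The last map takes a class $z$ with $\exp^*(z)=a'$ to $\pm a'\cup\log\chi$. Thus the bases of $H^1$ that define $\theta(D'\kappa)$ and $\theta(D\kappa)$ differ by the replacement of $\exp(a')$ with $z$. This says that $\theta(D\kappa)=\pm\theta(D'\kappa)\otimes q$. ∎

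**4.3.** Let $\rho$ be an absolutely irreducible representation with finite image and of dimension greater than one. For $\lambda\in\overline{\mathbb Q}_p^\times$, let $N(\rho,\lambda)$ be $D(\rho)$ with $\varphi$ replaced by $\lambda\varphi$. It has trivial filtration, and its Weil–Deligne representation is $\rho\otimes u(\lambda)$. Proposition 4.2.1 and Lemma 4.1.2 give, for every integer $j$,
$$b(N(\rho,p^j),\kappa)=\delta(\rho(-j)\otimes\kappa)-\delta(\rho(-j)).\tag{4.3.1}$$

**Proposition 4.3.2.** *Let $\kappa\in\mathcal W$ be de Rham with $w(\kappa)\leq0$. Then there are constants $\beta_0$ and $\beta_1$ such that, for all $\lambda$,*
$$b(N(\rho,\lambda),\kappa)=\beta_0+\beta_1v(\lambda).$$

*Proof.* It suffices to prove this on each closed annulus $\operatorname{Sp}A$ given by $|v(\lambda)|\leq R$, with $R$ a positive integer. Let $N$ be the family of the modules $N(\rho,\lambda)$ over $A$.

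We claim that the elements $\xi(N(\rho,\lambda)\kappa)$ are the values of a generator of $\Delta(N\kappa)$ over $A$. The perfect complex $R\Gamma(N\kappa)$ has cohomology only in degree one at every point. So $H^1(N\kappa)$ is a projective $A$-module whose formation commutes with specialization. The localization maps of $N\kappa$ are those of $D(\rho)\kappa$ multiplied by $\lambda^{-n}$. They induce an $A$-linear map
$$\exp^*\colon H^1(N\kappa)\to A\otimes_ED_{\rm dR}(D(\rho)\kappa).$$
All jumps are equal to $-w(\kappa)\geq0$. By (4.1.3), this map is an isomorphism at every point, and hence an isomorphism. So $\theta$ is a generator over $A$. The factor $\Gamma^*$ and the element $t^h\iota_n(\varphi^nx)$ do not depend on $\lambda$. The local constant is a constant times $\lambda^{a}$, where $a$ is the exponent of the conductor of $\rho\otimes\kappa$. This proves the claim. It applies equally to the trivial character.

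Now twist $N$ by the universal character over $B$. The fundamental line is a line bundle on the product of an annulus and a disc. After extension of scalars to $\mathbb C_p$, such a line bundle is trivial by a theorem of van der Put, [24, Th. 3.25]. Let $s(\lambda,-)$ be a generator. For each $\lambda$, it can be used in Definition 4.1.1. By the claim, $b(N(\rho,\lambda),\kappa)$ is then the valuation at $\lambda$ of the analytic unit
$$\frac{\xi(N\kappa)}{s(-,\kappa)}\cdot\frac{s(-,1)}{\xi(N)}$$
on the annulus. The valuation of a unit on an annulus is an affine function of $v(\lambda)$. ∎

**Corollary 4.3.3.** *Let $\kappa\in\mathcal W$ be de Rham with $w(\kappa)\leq0$. Suppose that $\delta(\rho\otimes\kappa)=\delta(\rho(1)\otimes\kappa)=0$ for all $\rho$ as above. Then $\delta(V\otimes\kappa)=\delta(V)$ for every de Rham representation $V$.*

*Proof.* By (4.3.1) and Proposition 2.1.1, the affine function of Proposition 4.3.2 vanishes at $\lambda=1$ and at $\lambda=p^{-1}$. So it vanishes identically.

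An absolutely irreducible Weil–Deligne representation has trivial monodromy operator, and it is an unramified twist of a representation with finite image. So Proposition 4.2.1 shows that $b(D,\kappa)=0$ for every cuspidal $D$.

Finally, a Jordan–Hölder filtration of $W(D(V))$ gives a filtration of $D(V)$ whose graded pieces are de Rham and are either cuspidal or of rank one. The corollary follows from Lemma 4.1.2. ∎

## 5. The vanishing of $\delta(V)$

**5.1.** We begin with characters of finite order.

**Proposition 5.1.1.** *Let $V$ be de Rham. If $\eta\in\mathcal W$ has finite order, then $\delta(V\otimes\eta)=\delta(V)$. If all jumps of $V$ are nonnegative, then $\delta(V)\geq0$. If all jumps are negative, then $\delta(V)\leq0$.*

*Proof.* The representation $\rho\otimes\eta$ has finite image. So the first statement follows from Proposition 2.1.1 and Corollary 4.3.3. The second follows from the first and Theorem C. The third follows from the second by (1.3.1). ∎

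*Proof of Theorem D.* It remains to treat $\kappa=\langle\chi\rangle^{-1}=\omega\chi^{-1}$. Let $\rho$ be as in Section 4.3. For $j\in\mathbb Z$, put
$$F(j)=\sum_i\delta(\rho\,\omega^i(-j)),$$
where $\omega^i$ runs over the distinct powers of $\omega$. By (4.3.1),
$$F(j+1)-F(j)=\sum_ib(N(\rho\,\omega^i,p^j),\kappa).$$
By Proposition 4.3.2, this is an affine function of $j$. So $F$ is a polynomial of degree at most two. By Proposition 2.1.1 it vanishes at $0$ and at $-1$, and hence $F(j)=c\,j(j+1)$ for some constant $c$.

Proposition 5.1.1 shows that every term of $F(1)$ is nonnegative, and that every term of $F(-2)$ is nonpositive. But $F(1)=F(-2)=2c$. So $c=0$, and every term of $F(1)$ is zero. In particular,
$$\delta(\rho\otimes\kappa)=\delta(\rho\,\omega(-1))=0.$$
We also have $\delta(\rho(1)\otimes\kappa)=\delta(\rho\,\omega)=0$. So Corollary 4.3.3 applies to $\kappa$. ∎

*Proof of Theorem A.* For $k$ large, all jumps of $V\otimes\langle\chi\rangle^{-k}$ are nonnegative. By Theorem D and Proposition 5.1.1,
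$$\delta(V)=\delta(V\otimes\langle\chi\rangle^{-k})\geq0.$$
The same holds for $V^*(1)$, so (1.3.1) gives $\delta(V)=0$. ∎

**5.2.** *Proof of Theorem B.* Let $\rho=\operatorname{Ind}_K^{\mathbb Q_p}\alpha$, let $V=\rho(n)$, and let $T=\operatorname{Ind}\mathcal O(\alpha)(n)$. The degree of $L/K$ is prime to $p$. So [15, Th. A] identifies the two $K$-groups in the statement with $H^1(T)$ and $H^2(T)$.

Since $n\geq2$, the map $1-\varphi$ is invertible on both crystalline terms in (1.2.1). Its determinant has valuation $-nf_\alpha$ on $D_{\rm cris}(V)$, and it is a unit on $D_{\rm cris}(V^*(1))$. Let $b$ generate $\det\mathcal O_L^\alpha$. By Definition 1.2.2, the element $\xi(V)$ is a unit times
$$(n-1)!^{-[K:\mathbb Q_p]}\;p^{-nf_\alpha}\cdot\exp(b)^{-1}\otimes f^{-1}(b).$$
With respect to $\det R\Gamma(\mathbb Q_p,T)$, the factor $\exp(b)^{-1}$ has valuation
$$\ell(H^2(T))-[H^1(T):\exp(\mathcal O_L^\alpha)].$$
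With respect to $\mathcal L(T)$, the factor $f^{-1}(b)$ has valuation $v(R)+v(\varepsilon(\rho(n)))$. By (2.1.2), this is
$$v(\varepsilon(\rho^*))+v(\varepsilon(\rho))-na=(1-n)a.$$
The stated formula is now the equation $\delta(V)=0$. ∎
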